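\documentclass[11pt,a4paper]{article}
\usepackage[margin=80pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\title{A Massive Relativistic Continuum Limit of the Abelian\\ Kogut--Susskind Hamiltonian in $2+1$ Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the continuum limit of compact $U(1)$ lattice gauge theory in two space dimensions, for the full Kogut--Susskind Hamiltonian including its magnetic term. As the coupling $g$ tends to zero, the theory generates a mass $m(g)$ that is exponentially small in $1/g^2$. On the scale $1/m(g)$, the ground state and the real-time evolution converge to those of the Klein--Gordon field of mass one, uniformly in all large volumes. This establishes Polyakov's massive dual photon for the Hamiltonian theory; such a limit was known for the Euclidean Villain action. We also prove that static charges are linearly confined at every coupling.
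\end{abstract}

\section{Introduction}

The Hamiltonian lattice gauge theory of Kogut and Susskind \cite{KS} is meant to approximate a relativistic quantum field theory. The operator algebraic program described by van Nuland \cite[Part II]{vN} asks for a precise version of this statement: a continuum system that carries the time evolution of the gauge field, is Lorentz invariant, and defines a local quantum theory. On a finite lattice, van Nuland and Stienstra \cite{vNS} found a C*-algebra that is preserved by the full abelian dynamics. The continuum algebra of \cite[Chapter 5]{vN}, however, is only shown to be preserved by the electric part.

We include the magnetic part and take a scaling limit in the ground state, in two space dimensions. Here the compactness of the gauge group is expected to change the outcome completely. The photon is massless to all orders of perturbation theory, but Polyakov \cite{Po} argued that magnetic monopoles give it a mass and confine electric charges (see also \cite{BMK}, and \cite{DQSW} for the Hamiltonian theory). We prove that the continuum limit is indeed massive.

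\paragraph*{Precise formulation of the result.}
Let $\Lambda$ be a finite square of plaquettes, labeled by sites $x\in\Z^2$. The Hamiltonian is
\begin{equation}\label{eq:KS}
H_\Lambda=\frac{g^2}{2}\sum_eE_e^2+\frac1{g^2}\sum_{x\in\Lambda}(1-\cos\theta_x),
\end{equation}
where $E_e$ is the integer electric flux on the edge $e$ and $\theta_x$ is the plaquette angle. Write $e=\{x,y\}$ for the edge between the plaquettes $x$ and $y$. On the gauge invariant subspace, Gauss's law gives $E_e=h_x-h_y$ for unique integers $h_x$ that vanish outside $\Lambda$. This subspace is thus $\ell^2(\Z^\Lambda)$, and $e^{i\theta_x}$ shifts $h_x$ by one. On it, $H_\Lambda$ has a unique ground state.

Given $m>0$ and a square $\Lambda_g$, let $\Omega_g$ be the ground state and $\mathcal E_g$ its energy. For real $f\in C_c^\infty(\R^2)$ and $t\in\R$, put
\[
H_g:=\frac{H_{\Lambda_g}-\mathcal E_g}{m},\qquad
\Phi_g(f):=gm^{3/2}\sum_xf(mx)h_x,\qquad
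W_g(f,t):=e^{itH_g}e^{i\Phi_g(f)}e^{-itH_g}.
\]
Let $\Omega,H,\Phi(f),W(f,t)$ be the corresponding objects for the free scalar field of mass one on $(2+1)$-dimensional Minkowski space.

\begin{thm}\label{thm:main}
There exist $c,C>0$ and a function $m=m(g)$, defined for small $g$ and satisfying
\[
e^{-C/g^2}\le m(g)\le e^{-c/g^2},
\]
with the following property. For any squares $\Lambda_g$ containing $[-m^{-4},m^{-4}]^2\cap\Z^2$, all real $f_1,\dots,f_k\in C_c^\infty(\R^2)$ and all $t_1,\dots,t_k\in\R$,
\[
\lim_{g\to0}\langle\Omega_g,W_g(f_1,t_1)\cdots W_g(f_k,t_k)\Omega_g\rangle
=\langle\Omega,W(f_1,t_1)\cdots W(f_k,t_k)\Omega\rangle .
\]
\end{thm}

There is no upper bound on $\Lambda_g$, so the infinite volume limit may be taken first. The electric field is the rotated gradient of $h$, and the magnetic field $\sin\theta_x$ is a multiple of its time derivative, so both are described by $\Phi$. The limit is a Poincar\'e covariant Haag--Kastler theory with energy spectrum $\{0\}\cup[1,\infty)$. No mass term or counterterm is added to \eqref{eq:KS}.

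The other half of Polyakov's prediction holds without restriction on $g$.

\begin{thm}\label{thm:conf}
For every $g>0$ there exists $\sigma>0$ such that the following holds for all $\Lambda$. If static charges $\pm1$ are placed on a lattice line at distance $R$, the ground state energy of $H_\Lambda$ increases by at least $\sigma R$.
\end{thm}

Theorem \ref{thm:main} concerns the scaling limit. We do not prove a volume independent spectral gap at fixed $g$, and we do not compute the limit of $g^2\log m(g)$.

\paragraph*{Prior results.}
The closest result is that of G\"opfert and Mack \cite{GM}, who proved both the massive limit and confinement for the Euclidean \emph{Villain} action. That model is exactly a free photon together with a Coulomb gas of monopoles, and their expansions start from this fact. For cosine interactions less is known. Gross \cite{Gr} obtained the massless limit, in which monopoles disappear, on the electric sector of the Wilson theory. For the same theory, logarithmic confinement is classical (see \cite{Ch}), and Tomar \cite{To} recently proved the area law by comparison with diluted Villain models. That comparison changes the coupling by a constant factor, and does not identify a scaling limit. For \eqref{eq:KS} the mass has been studied by variational and numerical methods, e.g.\ in \cite{DQSW,MH}. To our knowledge, a massive limit has not been constructed for either cosine model.

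\paragraph*{Methods.}
The cosine makes photons interact with a strength of order $g^2$, which is enormous compared to $m^2$. We must nevertheless control the mass term up to a \emph{relative} error $o(1)$. We do this without expanding in monopoles.

Let $S$ be the effective action of the averages of $h$ over blocks of side $\ell$, with $1\ll\ell\ll1/m$. As $h$ is integer valued, $S$ is periodic in the direction $\one$ of constant fields. An inequality of Regev and Stephens-Davidowitz \cite{RSD} shows that the Hessian of $S$ is largest at the origin. Hence $\partial_\one S$ is bounded everywhere in terms of the single unknown number $\partial^2_\one S(0)$, which we use to define $m^2$. Independently, we prove that the $k$th derivative of $S$ is at most of order $\ell^{1-k/2}$. For large $k$ this is smaller than $m^2$. Interpolating between the two bounds shows that the mass term is constant, to relative accuracy, on all relevant fields.

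The derivative bounds come from coupling Langevin dynamics, a technique developed for gradient fields in \cite{FS} (see also \cite{NS}), and from the heat kernel arguments of Nash and Davies \cite{Da}.

\paragraph*{Notations.}
We write $\beta:=g^{-2}$ and $\phi:=gh$. From \S\ref{sec:one} until Section \ref{sec:conf}, $g$ is sufficiently small. The constants $c,C>0$ are independent of $g$ and of the volume, and may change between lines. We write $A\lesssim B$ if $A\le\beta^CB$, where $C$ may depend on the order of a derivative. A quantity is \emph{negligible} if it is $O(e^{-N\beta})$ for every $N$. Distances are denoted by $d$.

\section{Auxiliary technical results}

\subsection{Correlation inequalities}

The operator $-\beta(1-\cos\theta)$ generates the walk on $g\Z$ that jumps by $\pm g$, each at rate $\beta/2$. By the Feynman--Kac formula, $e^{-TH_\Lambda}$ is described by independent walks $\phi_x$ with the weight $\exp(-\frac12\int\sum_{\{x,y\}}(\phi_x-\phi_y)^2dt)$.

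Consider finitely many such walks, on circles or intervals and possibly pinned to $0$ at some times, together with finitely many real variables with Lebesgue measure. A probability measure obtained from these by a weight $e^{-Q/2}$, with $Q\ge0$ a quadratic form, is called \emph{centered}. We use the same word for the ground state process, which is a limit of such measures.

\begin{lem}\label{lem:ineq}
Let $\lambda$ be a linear functional of a field with a centered law.
\begin{enumerate}
\item The variance of $\lambda$ does not decrease if the measure is tilted by the exponential of a linear functional, or if pinned values are moved away from $0$. It does not increase if $Q$ is increased or pins at $0$ are added.
\item We have $\E\cos\lambda\ge e^{-\Var(\lambda)/2}$.
\item If $\lambda=\lambda_0+\sum_x\int w_x\,d\phi_x$ with $\lambda_0^2\le\sigma^2Q$, then
\[
\log\E e^\lambda\le\tfrac12\sigma^2+\beta\sum_x\int(\cosh(gw_x)-1),\qquad \Var\lambda\le\sigma^2+\sum_x\int w_x^2 .
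\]
\end{enumerate}
\end{lem}

\begin{proof}
For a lattice $\mathcal L$ in a Euclidean space, let $\varrho(x)=\sum_{y\in\mathcal L+x}e^{-\pi|y|^2}$. The theorem of \cite{RSD} states that
\begin{equation}\label{eq:RSD}
\varrho(x)^2\varrho(y)^2\le\varrho(0)^2\varrho(x+y)\varrho(x-y).
\end{equation}
Replace real variables by fine lattices, and each walk by the walk with time step $\varepsilon$ in which a step $gj$ has weight $(\varepsilon\beta/2)^{j^2}$. This exhibits a centered measure as a limit of Gaussian weights on lattices. Nonzero pinned values become linear tilts. The first claim of (i) is the second order term of \eqref{eq:RSD} at $y=0$. The second claim follows, because $e^{Q'/2}$ is a mixture of linear tilts when $Q'\ge0$. For the dual lattice and $x=y$, \eqref{eq:RSD} reads $\E\cos2\lambda\ge(\E\cos\lambda)^4$, and iteration gives (ii).

Part (iii) is Gaussian domination, cf.\ \cite{FP}. Discretize time, and write $e^{-Q/2+\lambda_0}$ and each tilted transition probability as Fourier integrals. The tilt multiplies the modulus of the first transform by at most $e^{\sigma^2/2}$. The others are $\exp(\varepsilon\beta(\cos(\theta+igw)-1))$, whose modulus grows by at most $\exp(\varepsilon\beta(\cosh(gw)-1))$. Without tilt all transforms are positive, and summation over the field produces a positive measure in the Fourier variables. This gives the first bound, and its second order term is the second bound.
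\end{proof}

A representation as in (iii) is a flow, and the variance bound is its energy. Space-time is three-dimensional, so there are unit flows of bounded energy and bounded size from a point to infinity, and from a point to the uniform distribution on any cube containing it. By the Sobolev inequality, the ground state process satisfies
\begin{equation}\label{eq:sob}
\Var\Big(\sum_x\int F\phi_x\,dt\Big)\le C\|F\|^2_{L^{6/5}(\Z^2\times\R)} .
\end{equation}

We will also use the Landau--Kolmogorov inequality, to which we refer as \emph{interpolation}. If $f$ is smooth on the unit ball of a normed space and $j<k$, then on the ball of radius $\frac12$,
\begin{equation}\label{eq:LK}
\|f^{(j)}\|\le C_k\big(\|f\|_\infty+\|f\|_\infty^{1-j/k}\|f^{(k)}\|_\infty^{j/k}\big).
\end{equation}
This follows from the one-variable case by polarization, so $C_k$ is independent of the space.

\subsection{A single plaquette in an external field}\label{sec:one}

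Let $I$ be a circle of integer length at least $\beta^2$, or an interval with integer endpoints at which the walk is pinned to values in $[-K,K]$. For a bounded function $a$ on $I$, give the walk the weight $\exp(-4\int(\phi-a)^2)$. Let $e^{-v(a)}$ be the total mass, $\langle\cdot\rangle_a$ the normalized expectation, and $G_a(s,t)$ the covariance. Then $v''(a)=8-64G_a$, and the higher derivatives of $v$ are multiples of the cumulants of $\phi$.

\begin{defi}
The function $a$ is \textbf{$K$-tame} if $|\int_Ja|\le K|J|^{1/3}$ for all dyadic intervals $J$ with $|J|\le1$.
\end{defi}

\begin{prop}\label{prop:one}
Let $\beta\le K\le e^\beta$ and let $a$ be $K$-tame.
\begin{enumerate}
\item The moment $\langle\phi(t_1)\cdots\phi(t_k)\rangle_a$ is bounded by $K^{C_k}$. It changes by at most $K^{C_k}e^{-c_kd}$ if $I$ and $a$ are changed, within our assumptions, at distance at least $d$ from all $t_j$. The corresponding cumulant is bounded by $K^{C_k}e^{-c_k\operatorname{diam}\{t_j\}}$.
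\end{enumerate}
If $I$ is a circle, we moreover have the following.
\begin{enumerate}[resume]
\item $G_a\ge0$, and $G_a(s,t)\ge c$ whenever $d(s,t)\le K^{-C}$.
\item The function $\rho_a(t):=8-64\int G_a(t,s)\,ds$ satisfies $|\rho_a|\le K^Ce^{-c\beta}$.
\item The Fourier multiplier of $v''(0)$ at frequency $\omega$ is at most $(1+o(1))\omega^2+e^{-c\beta}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: loss of memory.} The walk has nearest neighbor jumps, so it satisfies the FKG inequality. Thus $G_a\ge0$, and the law on an interval is stochastically increasing in $a$ and in both end values.

On $[s,s']$, with $s'\ge s+1$, raise the left end value by $g$, and let $\Delta(t)\ge0$ be the resulting change of $\langle\phi(t)\rangle$. Raising both ends has a larger effect. It is equivalent to shifting the path by $g$ and replacing $a$ by $a-g$. Therefore
\[
\Delta(t)\le g-8\int_0^g\!\!\int G_{a-b}(t,t')\,dt'\,db\le g .
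\]
So conditional means are increasing and $1$-Lipschitz in the starting point. By the Markov property, $\Delta$ is nonincreasing. Averaging over $t\in[s,s+1]$ gives
\[
\Delta(s+1)\le g\Big(1-8\inf_b\Var_{a-b}\int_s^{s+1}\phi\Big).
\]
By Lemma \ref{lem:ineq}(i), this variance is at least its value for $a=0$ and $\phi(s)=\phi(s+1)=0$. That value is at least $c$, by Donsker's theorem. Iterating, $\Delta(t)\le Cge^{-c(t-s)}$.

The new law of $\phi(t)$ lies stochastically between the old law and its shift by $g$. In the quantile coupling the two values therefore differ by $0$ or $g$, the latter with probability at most $Ce^{-c(t-s)}$. The same holds for the right end.

\emph{Step 2: proof of (i).} Consider an interval $J$ with integer endpoints and zero end values, and let $N$ be the number of jumps. Write $a=\bar a+A'$, where $\bar a$ is the average of $a$ over dyadic intervals of length about $K^{-3}$, and $A$ vanishes at the ends of $J$. Tameness gives $|\bar a|\le CK^3$ and $|A|\le C$. Partial integration yields
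\[
-4\int\phi^2+8\int a\phi\le CK^6|J|+CN .
\]
The zero path has probability $e^{-\beta|J|}$ for the free walk, so
\begin{equation}\label{eq:jumps}
\langle e^N\rangle_a\le e^{CK^6|J|}.
\end{equation}
For general $I$, condition on the values at integer times at distance about $d$ on both sides of $t$, using an end of $I$ if that is closer. Step 1 and \eqref{eq:jumps} give
\[
\|\phi(t)\|_{L^p}\le C_pK^6d+2K+2(Ce^{-cd})^{1/p}\sup_s\|\phi(s)\|_{L^p}.
\]
Choosing $d=d(p)$ large, we find $\|\phi(t)\|_{L^p}\le C_pK^6$.

Now pin the path to $0$ at all integer times at distance at least $d$ from all $t_j$. By Step 1 and monotone coupling, this changes the law of $(\phi(t_j))_j$ by at most $K^{C_k}e^{-cd}$ in total variation. By H\"older's inequality, the moment changes by at most $K^{C_k}e^{-c_kd}$. The pinned moment depends only on the local data, and factorizes over groups of points separated by pins. This proves (i).

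\emph{Step 3: proof of (ii).} As in Step 1, $G_a(t,t)\ge c$. It thus suffices to show that $\langle(\phi(s)-\phi(t))^2\rangle_a=o(1)$ for $d(s,t)\le K^{-C}$. By Step 2 we may work on an interval of length at most $\beta^2$ with zero ends. There $N\le K^9$, except with probability $e^{-K}$. On that event, moving one jump by at most $K^{-9}$ changes the weight by a bounded factor. Given $N$, the signs and the other jump times, each (unordered) jump time therefore has density at most $CK^9$. So a jump occurs between $s$ and $t$ with probability at most $CK^{18}d(s,t)+e^{-K}$, and the Cauchy--Schwarz inequality finishes the argument.

\emph{Step 4: proof of (iii) and (iv).} For a constant $b$ and a circle of length $T$,
\[
e^{-v(b)}=\Tr e^{-TH(b)},\qquad H(b)=4(\phi-b)^2+\beta(1-\cos\theta).
\]
The $H(b)$ are the Bloch fibers of $-4g^2\partial_\theta^2+g^{-2}(1-\cos\theta)$ on $\R$. By \cite{Si}, the lowest band of this operator has width at most $e^{-c\beta}$, and the first two bands converge to the oscillator levels $\frac12\sqrt8$ and $\frac32\sqrt8$.

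By (i), it suffices to prove (iii) for $T=\lceil\beta^2\rceil$. Since $\Tr e^{-H(b)}\le C/g$, the higher bands contribute negligibly, so $|v(b)-v(0)|\le e^{-c\beta}$. Interpolation and (i) give $|T\rho_0|=|\partial_b^2v(0)|\le e^{-c\beta}$.

For general $a$, the kernel $P_a:=G_a-G_0$ is positive semidefinite by Lemma \ref{lem:ineq}(i). As $v(a+b)$ has period $g$ in $b$, the nonnegative function
\[
b\mapsto64\iint P_{a+b}=T\rho_0-\partial_b^2v(a+b)
\]
has mean $T\rho_0$. Its Lipschitz constant is at most $K^C$, so it is bounded by $K^Ce^{-c\beta}$. Now (iii) follows from $\rho_a=\rho_0-64P_a1$ and $|P_a1(t)|^2\le P_a(t,t)\iint P_a$.

For (iv) we may, by (i), replace the circle by $\R$. There $\hat G_0(\omega)$ is a positive combination of functions $(E^2+\omega^2)^{-1}$ with $E^2\ge8-o(1)$. Hence $\hat G_0(\omega)\ge\hat G_0(0)(1-\omega^2/(8-o(1)))$, and $64\hat G_0(0)=8-\rho_0$.
\end{proof}

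\section{The effective action of block averages}\label{sec:block}

Fix $\ell:=\lceil e^{\epsilon\beta}\rceil$, where $\epsilon>0$ is a small constant chosen below, and let $\delta:=2^{-\lceil\beta^2\rceil}$. This section shows that the effective action at scale $\ell$ is quadratic up to a small relative error. The result is Proposition \ref{prop:hess}.

\subsection{A real field on the edges}

To each edge $e=\{x,y\}$ we attach a real step function $a_e$ of time, with mesh $\delta$. If $\Pi$ is the projection onto such functions, then
\begin{equation}\label{eq:HS}
\int e^{-\|\phi_x-a_e\|^2-\|\phi_y-a_e\|^2}da_e=\text{const}\cdot e^{-\frac12\|\phi_x-\phi_y\|^2-\frac12\|(1-\Pi)(\phi_x+\phi_y)\|^2}.
\end{equation}
Given $a$, the walks are independent. Integrating them out gives the action
\[
\A(a):=\sum_x\Big(v(a_x)+\sum_{e\ni x}\|a_e-a_x\|^2\Big),\qquad a_x:=\frac14\sum_{e\ni x}a_e .
\]

A \emph{cell} $z=(x,t)\in\Z^3$ consists of the two edges from $x$ in the positive directions, during $[t,t+1)$. A \emph{block} $B$ is a cube of $\ell^3$ cells, and blocks are again labeled by $\Z^3$. Let $X_B(a)$ be $\sqrt\ell$ times the mean of $a$ over $B$. As an operator on $L^2$, $X$ has norm at most $\ell^{-1}$.

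We first work on a torus of $n^3$ blocks, with $n\lesssim1$ to be fixed in \S\ref{sec:loc}. For $Y\in\R^{n^3}$ define
\begin{equation}\label{eq:S}
e^{-S(Y)}:=\int e^{-\A(a)-\frac12|X(a)-Y|^2}da,
\end{equation}
and let $\mu^Y$ be the normalized integrand. Together with the walks, $\mu^0$ is centered, and $\mu^Y$ is a linear tilt of it. We have $\nabla S(Y)=Y-\mu^Y(X)$ and $S''(Y)=1-\operatorname{Cov}_{\mu^Y}(X)$.

\begin{defi}
With $\one=(1,\dots,1)$, we put $\kappa:=n^{-3}\partial_\one^2S(0)$ and define the \textbf{mass} by $m^2:=\kappa/\ell^2$.
\end{defi}

Let $\K_K$ be the set of fields for which every $a_e$ is $K$-tame. It is a product over cells of convex sets. Let $|u|_z$ be the $L^2$-norm of $u$ on the cell $z$, and $\|u\|_*:=\sup_z|u|_z$. For points $i=(e,s)$ and $j=(e',t)$, set
\[
|\nabla u|_z^2:=\int_{i\in z}\int_{j:\,e\cap e'\neq\emptyset}e^{-\sqrt{d(s,t)}}(u_i-u_j)^2,\qquad
[u]_z^2:=|\nabla u|_z^2+\ell^{-2}|u|_z^2 .
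\]

\begin{lem}\label{lem:struct}
If $\epsilon$ is small enough, the following holds for $a\in\K_K$, with constants independent of $n$.
\begin{enumerate}
\item Let $\beta\le K\le\ell$. Then $\A''(a)=L+r$, where $r$ is a function with $|r|\le\ell^{-2}$ and $-L$ generates a symmetric Markov semigroup. Moreover,
\[
\langle u,Lu\rangle\ge K^{-C}\sum_z|\nabla u|_z^2,\qquad M:=\A''(a)+X^*X\ge K^{-C}\ell^{-2}.
\]
\item Let $K=\beta^2$. If $w$ is constant on cells and $\log w$ is $\lambda$-Lipschitz with $\lambda\le c$, then
\[
\langle w^2u,Lu\rangle\ge\langle wu,Lwu\rangle-\beta^C\lambda^2\|wu\|^2 .
\]
\item Let $K=\beta^2$ and $k\ge2$. Then
\[
|\A^{(k+1)}(a)(\,\cdot\,,u_1,\dots,u_k)|_z\lesssim\sum_{z'}e^{-c_kd(z,z')}[u_1]_{z'}[u_2]_{z'}\prod_{j\ge3}\|u_j\|_* .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Differentiating twice gives
\begin{equation}\label{eq:hessA}
\A''(a)(u,u')=\frac12\iint q(i,j)(u_i-u_j)(u'_i-u'_j)+\int ruu',
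\end{equation}
with $q(i,j)=4\sum_{x\in e\cap e'}G_{a_x}(s,t)\ge0$ and $r(e,t)=\frac14\sum_{x\in e}\rho_{a_x}(t)$. The bound on $L$ follows from Proposition \ref{prop:one}(ii), by joining any two times with a chain of steps of length $K^{-C}$. The Poincar\'e inequality on blocks gives $\|u\|^2\le C\ell^2(\sum_z|\nabla u|_z^2+|Xu|^2)$. As $|r|\le K^Ce^{-c\beta}$, part (i) holds for small $\epsilon$.

Part (ii) follows from $q\lesssim e^{-cd}$ and the identity
\[
(w_i^2u_i-w_j^2u_j)(u_i-u_j)=(w_iu_i-w_ju_j)^2-(w_i-w_j)^2u_iu_j .
\]

For (iii), differentiate \eqref{eq:hessA} in the directions $p,u_3,\dots,u_k$, all of $\|\cdot\|_*$-norm one, with $p$ supported in $z$. By Proposition \ref{prop:one}(i), the derivative of $q(i,j)$ is $\lesssim e^{-c_k(d(i,j)+d(i,z))}$, and that of $r(i)$ is $\lesssim e^{-c_kd(i,z)}$. The $\|\cdot\|_*$-unit ball around $a$ lies in $\K_{K+1}$. So the derivative of $r(i)$ is also $\lesssim e^{-c\beta/2}$, by \eqref{eq:LK} with exponent $\frac12$, where $c$ is the constant of Proposition \ref{prop:one}(iii). The geometric mean of the two bounds is $\lesssim\ell^{-2}e^{-c_kd(i,z)/2}$ for small $\epsilon$, independent of $k$.
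\end{proof}

\subsection{A parabolic estimate}

A \emph{cylinder} $Q$ of size $R\in[1,\ell]$ is the product of a cube of $R^3$ cells and an interval of length $R^2$ in an auxiliary time $s$. We write $\int_Q$ for the sum over its cells and the integral over $s$, and define
\[
\|f\|_{\mathcal M}:=\sup_QR^{-3}\int_Q|f_s|_z,\qquad
\tn D:=\sup_s\|D_s\|_*+\sup_Q\Big(R^{-3}\int_Q[D_s]_z^2\Big)^{1/2}.
\]

\begin{lem}\label{lem:para}
Let $M_s$ be the operator of Lemma \ref{lem:struct} along a continuous path in $\K_{\beta^2}$, on a bounded time interval. If $\partial_sD=-M_sD+f$ and $D_0=0$, then $\tn D\lesssim\|f\|_{\mathcal M}$, uniformly in the path and the interval.
\end{lem}

\begin{proof}
Put $A:=\sup_s\|D_s\|_*$ and $F:=\|f\|_{\mathcal M}$. From
$\frac12\partial_s\|D\|^2\le-\beta^{-C}\ell^{-2}\|D\|^2+A\sum_z|f|_z$ we obtain
\begin{equation}\label{eq:energy}
\sup_s\|D_s\|^2\lesssim\ell^3AF .
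\end{equation}

Fix a time $s_0$ and a unit vector $p_0$ supported in one cell $z_0$. Let $\partial_\tau p=-L_{s_0-\tau}p$ for $\tau\le\tau_0:=\min(s_0,\ell^2)$. The Markov property gives $\|p_\tau\|_{L^1}\le C$. The Poincar\'e inequality on boxes of size $R\le\ell$ gives
\[
\|p\|^2\le CR^2\sum_z|\nabla p|_z^2+CR^{-3}\|p\|_{L^1}^2 .
\]
Hence $\|p_\tau\|^2\le CR^{-3}+\exp(-\beta^{-C}\tau/R^2)$. Optimizing over $R$ yields $\|p_\tau\|^2\lesssim(1+\tau)^{-3/2}$. The adjoint evolution is of the same type, so splitting $[0,\tau]$ in half gives $\|p_\tau\|_*\lesssim(1+\tau)^{-3/2}$. For $\tau\le4R^2$, Lemma \ref{lem:struct}(ii) also gives $|p_\tau|_z\le C\exp(-\beta^{-C}d(z,z_0)/R)$.

By the last two bounds, each range $R^2\le1+\tau\le4R^2$ contributes $\lesssim F$ to $\int|\langle p_\tau,f_{s_0-\tau}\rangle|\,d\tau$. There are $O(\beta)$ such ranges. Now
\[
\langle p_0,D_{s_0}\rangle=\langle p_{\tau_0},D_{s_0-\tau_0}\rangle+\int_0^{\tau_0}\big\langle p_\tau,(f-(r+X^*X)D)_{s_0-\tau}\big\rangle\,d\tau,
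\]
where $\|r+X^*X\|\le2\ell^{-2}$, and the first term vanishes if $\tau_0<\ell^2$. Using \eqref{eq:energy},
\[
A\lesssim\ell^{-3/2}\sup_s\|D_s\|+F\lesssim(AF)^{1/2}+F,
\]
so $A\lesssim F$.

Finally, let $Q$ have size $R$, and let $w=e^{-cd/R}$, with $d$ the distance to the cube of $Q$. Test the equation against $w^2D$, and use $\|(r+X^*X)D\|_*\le C\ell^{-2}A$. By Lemma \ref{lem:struct}(ii),
\[
\tfrac12\partial_s\|wD\|^2+\langle wD,LwD\rangle\le\beta^CRA^2+A\sum_zw_z^2|f|_z .
\]
On the cube, $|\nabla D|_z\le|\nabla(wD)|_z+CA/R$. Integrating over the time interval of $Q$ gives $\int_Q[D]^2\lesssim R^3(A^2+AF)$, which completes the proof.
\end{proof}

\subsection{Smoothness of the effective action}

Let $a^Y_s$ solve the Langevin equation
\begin{equation}\label{eq:lang}
da=-\nabla\big(\A+\tfrac12|X-Y|^2\big)(a)\,ds+\sqrt2\,d\omega_s .
\end{equation}
We use the same Brownian motion $\omega$ and the same initial value $a_0\sim\mu^0$ for all $Y$. This is a finite-dimensional equation with smooth drift. The drift grows linearly, since $|\langle\phi(t)\rangle_a|\le\|a\|_\infty+g$ by monotonicity. Put $s_*:=\ell^{C}$ with $C$ large, and $R_0:=\ell^{2/5}$.

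We also use Langevin processes with normal reflection in a compact convex set \cite{Ta}. Their stationary law is the conditioned measure, and the reflection never increases the distance to a point of the set.

\begin{lem}\label{lem:lang}
There is an event $\G$ with negligible complement on which, for all $|Y|\le2R_0$, $s\le s_*$ and $k\ge1$,
\[
a_s^Y\in\K_{\beta^2},\qquad\|\partial_Y^ka_s^Y\|_*\lesssim\ell^{-k/2}.
\]
For these $Y$, the difference $\mu^Y(X)-\E[X(a^Y_{s_*});\G]$ is negligible.
\end{lem}

\begin{proof}
Let $\lambda(a)=|J|^{-1/2}\int_Ja_e$ with $|J|\le1$. Lemma \ref{lem:ineq}(iii), with a flow to the surrounding block, gives $\mu^0(e^{\pm\lambda})\le C$. Tameness asks that $|\lambda|\le K|J|^{-1/6}$. Summing over $e$ and dyadic $J$,
\begin{equation}\label{eq:tame}
\mu^0(\K_K^c)\le C(n\ell)^3e^{-K}.
\end{equation}
The process $a^0$ is stationary and reversible. On each unit time interval, the increments of $\lambda(a^0_s)$ are therefore a combination of a forward and a backward Brownian motion \cite{LZ}, and their supremum has Gaussian tails. The same union bound shows that
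$\G:=\{a_s^0\in\K_{\beta^2/2}\text{ for all }s\le s_*\}$ has negligible complement.

Let $D_k$ be the $k$th derivative of $a^Y$ in a unit direction $u$, and suppose that $a^Y$ stays in $\K_{\beta^2}$. Then $\partial_sD_1=-M_sD_1+X^*u$ and $\|X^*u\|_*\le\ell^{-5/2}$. Lemma \ref{lem:para} gives $\tn{D_1}\lesssim\ell^{-1/2}$. Since $R_0\ell^{-1/2}=\ell^{-1/10}$, continuity along the segment from $0$ to $Y$ shows that $\|a_s^Y-a_s^0\|_*\le1$ on $\G$. This justifies the supposition.

For $k\ge2$, $D_k$ solves the same equation with a source that is a finite sum of terms $\A^{(j+1)}(\,\cdot\,,D_{k_1},\dots,D_{k_j})$, where $j\ge2$ and $k_1+\dots+k_j=k$. By Lemma \ref{lem:struct}(iii) and the Cauchy--Schwarz inequality, such a term has $\mathcal M$-norm $\lesssim\prod_i\tn{D_{k_i}}$. By induction, $\tn{D_k}\lesssim\ell^{-k/2}$.

For the last claim, note that $1\le\mu^0(e^{X\cdot Y})\le e^{|Y|^2/2}$. Hence $\mu^Y(\K_\ell^c)\le e^{|Y|^2}\mu^0(\K_\ell^c)^{1/2}$ is negligible, and the $k$th moments of $X$ under $\mu^Y$ are at most $e^{C_k\beta}$. Run the stationary solution of \eqref{eq:lang} reflected in $\K_\ell$, with the same noise. On $\G$, its distance to $a^Y_s$ decays at rate at least $\ell^{-C}$, by Lemma \ref{lem:struct}(i) with $K=\ell$. The diameter of $\K_\ell$ is at most $e^{\beta^2}$, so the distance at time $s_*$ is negligible.
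\end{proof}

\begin{prop}\label{prop:smooth}
For $k\ge2$ and $|Y|\le R_0$ we have $\|S^{(k)}(Y)\|\lesssim\ell^{1-k/2}$.
\end{prop}

\begin{proof}
As $|X(u)|\lesssim\sqrt\ell\,\|u\|_*$, the $(k-1)$th derivative of $Y-\E[X(a_{s_*}^Y);\G]$ satisfies this bound. This function differs from $\nabla S$ by a negligible function whose $j$th derivatives are at most $e^{C_j\beta}$. By interpolation, all derivatives of the difference are negligible.
\end{proof}

\subsection{The mass term}

The next proposition is the central step of the proof.

\begin{prop}\label{prop:mass}
We have $e^{-C\beta}\le m\le e^{-c\beta}$, with $c$ independent of $\epsilon$. For every block $B$ and all $Y$ with $|Y|_\infty\le4\beta^2$,
\[
\partial_B\partial_\one S(Y)=\kappa\,\big(1+O(\ell^{-1/4})\big).
\]
\end{prop}

\begin{proof}
Substitute $a\to a+tu$ in \eqref{eq:S} and differentiate twice. Using Lemma \ref{lem:ineq}(i),
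\begin{equation}\label{eq:CR}
S''(0)(Xu,Xu)\le\mu^0(\A''(u,u))\le\A''(0)(u,u).
\end{equation}
For $u=1$ this says $m^2\le\rho_0\le e^{-c\beta}$.

Shifting all walks by $g$ shows that $b\mapsto e^{-S(b\sqrt\ell\one)}$ has period $g$. Let $Z_j$ be its Fourier coefficients. Treat $b\in\R$ as an extra variable, and remove the redundant shift by pinning $\phi_0(0)=0$. This is a centered measure, and $Z_j/Z_0=\E\cos(2\pi jb/g)$. By Lemma \ref{lem:ineq}(iii), $\Var b=\Var(b-\phi_0(0))\le C$. By Lemma \ref{lem:ineq}(ii), $Z_j\ge0$ and $Z_1\ge e^{-C\beta}Z_0$. Therefore
\[
\ell n^3\kappa=4\pi^2\beta\,\frac{\sum j^2Z_j}{\sum Z_j}\ge\frac{Z_1}{Z_0+Z_1},
\]
which gives the lower bound on $m$.

By Lemma \ref{lem:ineq}(i), $\partial_\one^2S(Y)\le n^3\kappa$ for \emph{all} $Y$. In the direction $\one$, the function $S$ has period $g\sqrt\ell$. Its derivative in that direction has a zero in each period, so
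\[
|\partial_\one S(Y)|\le g\sqrt\ell\,n^3\kappa\qquad\text{for all }Y.
\]
Consider $f(y):=\partial_\one S(R_0y)$ on the unit ball. We have just shown that $\|f\|_\infty\lesssim\sqrt\ell\,\kappa$. Proposition \ref{prop:smooth} gives $\|f^{(k)}\|_\infty\lesssim\ell^{1/2-k/10}$. Since $\kappa\ge e^{-C\beta}$, this is at most $\kappa$ for some $k$ independent of $g$. By \eqref{eq:LK}, $\|f''\|\lesssim\sqrt\ell\,\kappa$. In other words, the Hessian of $\partial_\one S$ is $\lesssim\ell^{-3/10}\kappa$ for $|Y|\le R_0/2$. Translation invariance gives $\partial_B\partial_\one S(0)=\kappa$, and the claim follows by integrating from $0$ to $Y$.
\end{proof}

We now fix $\epsilon$ so small that, in addition, $m\le\ell^{-2}$.

\subsection{Locality}\label{sec:loc}

Let $U$ be a cube of at most $e^{C\beta}$ blocks, and let $U^+$ be $U$ together with one surrounding layer of blocks. Freeze $a$ to $\beta^2$-tame values on $U^+\setminus U$. At the first and last time of $U^+$, pin the walks to values in $[-\beta^2,\beta^2]$. The sites that touch $U$ then define an action $\A_U$ for the field on $U$. We put
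\[
e^{-S_U(Y)}:=\int_{\K_{\beta^2}}e^{-\A_U(a)-\frac12|X(a)-Y|^2}da .
\]
All estimates below are uniform in the frozen data.

\begin{lem}\label{lem:local}
There is an integer $n_0$, independent of $n$ and with $\beta\le n_0\lesssim1$, such that the following holds for $n>4n_0$. Let $B$ have distance more than $n_0$ from $\partial U$, let $|Y'|\le R_0$, and let $Y_{B+B'}=Y'_{B'}$ for $|B'|_\infty\le n_0$. Then $\partial_BS_U(Y)-\partial_0S(Y')$ is negligible.
\end{lem}

\begin{proof}
Let $V$ be the cube of blocks within distance $n_0$ of $B$, identified with a subset of the torus. Let $a'$ be the stationary reflected Langevin process for the integrand of $e^{-S_U(Y)}$, driven on $V$ by the noise of $a^{Y'}$. Put $D:=(a'-a^{Y'})1_V$. On $\G$, both $a^{Y'}$ and $a^{Y'}+D$ lie in $\K_{\beta^2}$. On $V$ we have, apart from the reflection,
\[
\partial_sD=-\bar M_sD+f .
\]
Here $\bar M_s$ is the average of $M$ over the segment between these two fields, and $f$ is the difference between the torus drift at $a^{Y'}+D$ and the drift of $a'$. By Proposition \ref{prop:one}(i), $|f|_z\lesssim1$, and $f$ is negligible at distance $\beta^2$ or more from $\partial V$.

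Let $w=e^{-\lambda d}$, where $d$ is the distance in cells to $B$. On each block, $w$ varies by a factor $1+O(\lambda\ell)$. So Lemma \ref{lem:struct} gives
\[
\langle w^2D,\bar MD\rangle\ge(\beta^{-C}\ell^{-2}-\beta^C\lambda^2-C\lambda/\ell)\|wD\|^2 .
\]
We take $\lambda=\beta^{-C'}/\ell$ with $C'$ large, so that the first term dominates. The reflection does not increase $\|wD\|$, because $\K_{\beta^2}$ is a product over cells. Hence
\[
\partial_s\|wD\|\le-\beta^{-C}\ell^{-2}\|wD\|+\|wf\| .
\]
For $n_0=\lceil\beta^{C'+2}\rceil$ the last term is negligible. Therefore $X_B(D_{s_*})$ is negligible on $\G$, and Lemma \ref{lem:lang} completes the proof.
\end{proof}

We fix $n:=n_0^{15}$. By Lemma \ref{lem:local} and interpolation, $\partial_0\partial_BS(Y)$ is negligible for $|B|_\infty>n_0$ and $|Y|\le R_0/2$. Let $\Gamma$ be the convolution operator on $\ell^2(\Z^3)$ whose kernel is $\partial_0\partial_BS(0)$ for $|B|_\infty\le n_0$ and zero otherwise. We correct the kernel at $B=0$ by a negligible amount, so that its sum is $\kappa$. Blocks at distance more than $n_0$ from $\partial U$ are called \emph{interior}.

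\begin{prop}\label{prop:hess}
\begin{enumerate}
\item We have $\hat\Gamma(p)\ge\kappa+c|p|^2$ on $[-\pi,\pi]^3$, and $\hat\Gamma(p)=\kappa+(1+o(1))|p|^2$ for $|p|\le n^{-1/3}$.
\item If $|Y|_\infty\le3\beta^2$ and $u$ is supported on interior blocks, then
\[
|S_U''(Y)(u,u)-\langle u,\Gamma u\rangle|\le\ell^{-1/5}\langle u,\Gamma u\rangle .
\]
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $p\ne0$ be a momentum of the torus, and $u$ a real unit Fourier mode with this momentum. We bound the variance of $X\cdot u$ by Lemma \ref{lem:ineq}(iii). The term $|X|^2$ in $Q$ provides a representation of energy $1$. The remaining terms provide one of energy $\mathsf e\le|p|^{-2}+C$. Indeed, replacing $a$ by $\phi$ in $X\cdot u$ changes the square root of the energy by $O(1/\ell)$. The step function $\ell^{-5/2}u_B$ has norm $1/\ell$, and its frequencies other than $\pm p/\ell$ are at least $\pi/\ell$. The best convex combination of the two representations has energy $\mathsf e/(1+\mathsf e)$. Consequently
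\begin{equation}\label{eq:low}
\hat\Gamma(p)\ge|p|^2/(1+C|p|^2).
\end{equation}

Next let $p\in\frac{2\pi}n\{0,1\}^3\setminus\{0\}$. Apply \eqref{eq:CR} to $u=\Pi\cos(p\cdot(e,t)/\ell)$, where edges are identified with their midpoints. Then $Xu$ is a Fourier mode with $|Xu|^2=(\frac12+o(1))n^3\ell$. Proposition \ref{prop:one}(iv) gives $\A''(0)(u,u)\le(\frac12+o(1))n^3\ell|p|^2$. Together with \eqref{eq:low}, we find $\hat\Gamma(p)=(1+o(1))|p|^2$ for these $p$.

The kernel of $\Gamma$ is even and bounded, so $\hat\Gamma(p)=\kappa+\alpha(p)+O(n_0^7|p|^4)$ for a quadratic form $\alpha$. The values just found force $\alpha(p)=(1+o(1))|p|^2$. This proves (i) for $|p|\le n^{-1/3}$. For larger $p$, use \eqref{eq:low} at the nearest momentum of the torus, and the Lipschitz constant $Cn_0^4$ of $\hat\Gamma$.

(ii) For interior $B$, let $Y^B$ be the restriction of $Y$ to the blocks within distance $n_0$ of $B$, translated to the origin of the torus and extended by zero. The function $\partial_BS_U(Y)-\partial_0S(Y^B)$ is negligible, and its second derivatives are at most $e^{C\beta}$. By interpolation, its first derivatives are negligible too.

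Consider row $B$ of the symmetric matrix $\Delta:=S_U''(Y)-\Gamma$. Its entries are $\lesssim\ell^{-1/2}$ within distance $n_0$, by Proposition \ref{prop:smooth}, and negligible beyond. Its sum is $O(\ell^{-1/4}\kappa)$, by Proposition \ref{prop:mass}. The claim now follows from (i) and
\[
\langle u,\Delta u\rangle=\sum_Bu_B^2\sum_{B'}\Delta_{BB'}-\frac12\sum_{B,B'}\Delta_{BB'}(u_B-u_{B'})^2 .\qedhere
\]
\end{proof}

\section{The continuum limit}

We first take the limit in imaginary time, and then pass to the unitary evolution.

\subsection{Imaginary time}

For the ground state process in $\Lambda_g$ and $F\in C_c(\R^3)$, put
\[
\phi_g(F):=m^{5/2}\sum_x\int F(mx,mt)\phi_x(t)\,dt .
\]

\begin{prop}\label{prop:eucl}
As $g\to0$, $\phi_g(F)$ converges in law to a centered Gaussian of variance $\langle F,(1-\Delta)^{-1}F\rangle$.
\end{prop}

\begin{proof}
By \eqref{eq:sob} and density in $L^{6/5}$, we may assume that $F=(1-\Delta)\psi$ with $\psi\in C_c^\infty(\R^3)$. Put $\sigma^2:=\langle\psi,F\rangle$ and $u_B:=(m\ell)^{1/2}\psi(m\ell B)$. By Proposition \ref{prop:hess}(i) and Taylor's formula,
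\begin{equation}\label{eq:Gu}
(\Gamma u)_B=(m\ell)^{5/2}(F(m\ell B)+o(1)),\qquad\langle u,\Gamma u\rangle\to\sigma^2 .
\end{equation}

\emph{Step 1: reduction to block variables.} Let $U$ be a cube centered at the origin, with a side of $\lceil m^{-3}\rceil$ blocks. On the cells of $U^+$, replace the interaction by the integrand of \eqref{eq:HS}. This changes the law of $\phi$ negligibly in total variation. Indeed, $\E(\phi_x(s)-\phi_x(t))^2\le|s-t|$, so the extra term in the exponent has total expectation at most $\delta e^{C\beta}$.

Let $Y_B$ be $X_B(a)$ plus an independent standard Gaussian. By \eqref{eq:Gu}, \eqref{eq:sob} and Lemma \ref{lem:ineq}(iii), $\langle\Gamma u,Y\rangle-\phi_g(F)\to0$ in probability. Here the added Gaussians and the differences $a_e-\phi_x$ contribute a variance of at most $C|\Gamma u|^2\le C\kappa$.

We argue as for \eqref{eq:tame}, now with flows to infinity. Outside a negligible event, $a$ is $\beta^2$-tame, $|Y|_\infty\le\beta^2$, and $|\phi|\le\beta^2$ at the first and last time of $U^+$. Condition on these last values, on $a$ outside $U$, and on the non-interior $Y_B$. Except for conditions of total probability $o(1)$, the law of the interior $Y_B$ is within $o(1)$, in total variation, of
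\[
\nu\propto e^{-S_U(Y)}1_{\mathcal Q}(Y)\,dY,\qquad\mathcal Q:=\{|Y|_\infty\le2\beta^2\},
\]
and $\nu(\frac12\mathcal Q)=1-o(1)$. It remains to prove convergence under any such sequence of measures $\nu$.

\emph{Step 2: fluctuations.} Let $Z:=\partial_uS_U(Y)$. For fixed $t$ and $Y\in\frac34\mathcal Q$, Proposition \ref{prop:hess}(ii) gives
\[
S_U(Y+tu)-S_U(Y)=tZ+\tfrac12t^2\sigma^2+o(1).
\]
By a change of variables,
\[
\nu\big(e^{-tZ};\tfrac34\mathcal Q\big)=e^{t^2\sigma^2/2+o(1)}\,\nu\big(\tfrac34\mathcal Q+tu\big)\to e^{t^2\sigma^2/2}.
\]
So $Z$ converges to a centered Gaussian of variance $\sigma^2$.

The Brascamp--Lieb inequality \cite{BL} states that $\Var_\nu f\le\nu(\langle\nabla f,(S_U'')^{-1}\nabla f\rangle)$, with derivatives taken in the interior variables. With Proposition \ref{prop:hess}(ii) it gives
\[
\Var_\nu\big(Z-\langle\Gamma u,Y\rangle\big)\le C\ell^{-2/5},\qquad\Var_\nu\langle\Gamma u,Y\rangle\le C .
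\]
Hence $\langle\Gamma u,Y\rangle$ minus its mean has the same limit as $Z$.

\emph{Step 3: the mean.} Run the stationary reflected Langevin processes of $\nu$ and of its image under $Y\mapsto-Y$, with the same noise. Let $D$ be their difference. As $S$ is even, Lemma \ref{lem:local} shows that the two drift functions agree, up to a negligible error, at blocks of distance more than $3n_0$ from $\partial U$. At other blocks they differ by at most $\ell$.

Apart from the reflection, we thus have $\partial_sD=-\bar S''D+f$. Here $\bar S''$ is an average of Hessians of $S_U$, whose negligible entries beyond range $n_0$ we have moved into $f$. Fix $B$ in the support of $\Gamma u$, and let $w=e^{-m^2d(\cdot,B)}$. Then
\[
\langle w^2D,\bar S''D\rangle\ge(\tfrac12\kappa-\beta^Cm^2)|wD|^2\ge\tfrac14\kappa|wD|^2 .
\]
Near $\partial U$ we have $w\le e^{-c/m}$, so $|wf|$ is negligible. As in Lemma \ref{lem:local}, $D_B$ is negligible for large $s$. Its expectation is $2\nu(Y_B)$. Therefore the mean of $\langle\Gamma u,Y\rangle$ tends to zero.
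\end{proof}

\subsection{Real time}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The bounds on $m$ are in Proposition \ref{prop:mass}. By Lemma \ref{lem:ineq}(iii), the sharp-time field $m^{3/2}\sum_xf(mx)\phi_x(t/m)$ differs from a smooth average over a $t$-interval of length $\eta$ by a variable of variance $O(\eta)$. So Proposition \ref{prop:eucl} extends to the joint laws of sharp-time fields.

Let $P$ denote a linear combination of products of operators $e^{i\Phi(f)}$ and $e^{-tH}$, $t\ge0$, and let $P_g$ be the same expression on the lattice. By the Feynman--Kac formula,
\begin{equation}\label{eq:words}
\langle P_g\Omega_g,P'_g\Omega_g\rangle\to\langle P\Omega,P'\Omega\rangle .
\end{equation}
Write $\xi_g\to\xi$ if, for every $\eta>0$, there is a $P$ with $\|\xi-P\Omega\|<\eta$ and $\limsup\|\xi_g-P_g\Omega_g\|<\eta$. Then $\Omega_g\to\Omega$, and inner products converge by \eqref{eq:words}.

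This convergence is preserved by the contractions $e^{i\Phi(f)}$ and $e^{-tH}$. By the Stone--Weierstrass theorem, it is preserved by $\chi(H)$ for all $\chi\in C_0[0,\infty)$, and in particular by $e^{(it-\eta)H}$. Moreover,
\[
\|(1-e^{-\eta H_g})\xi_g\|\to\|(1-e^{-\eta H})\xi\|,
\]
and the right-hand side tends to zero with $\eta$. Hence $\xi_g\to\xi$ implies $e^{itH_g}\xi_g\to e^{itH}\xi$. Applying the factors $W_g(f_j,t_j)$ to $\Omega_g$ one at a time proves the theorem.
\end{proof}

\section{Confinement at every coupling}\label{sec:conf}

In this section $g>0$ is arbitrary and fixed, and of the previous results we only use Lemma \ref{lem:ineq}. We compare the theory with a planar model to which a Peierls argument applies.

\begin{proof}[Proof of Theorem \ref{thm:conf}]
In the charged sector $E=\nabla h+\gamma$, where $\gamma$ is the unit flux along the segment between the charges. Let $Z_s$ be the partition function on a time circle of length $T$ with weight $e^{-Q}$, where $Q=\frac{g^2}2\int|\nabla h+s\gamma|^2$. The increase in energy is $V=-\lim_{T\to\infty}T^{-1}\log(Z_1/Z_0)$.

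Let $\gamma_\perp$ be the part of $\gamma$ orthogonal to all $\nabla h$. It has unit divergence at a vertex with at most four edges. So Lemma \ref{lem:ineq}(iii) gives $V\ge\frac{g^2}2|\gamma_\perp|^2\ge g^2/8$, and we need only consider large $R$.

\emph{Step 1: comparison.} By Lemma \ref{lem:ineq}(i), a nonnegative quadratic form in $(h,s)$ has a larger expectation at $s=1$ than at $s=0$. Hence $Z_1/Z_0$ increases when $Q$ decreases. We may therefore enlarge $\Lambda$, and cut the time circle into slabs of length $l$ with free ends. Both operations decrease the quadratic form in the approximation used to prove Lemma \ref{lem:ineq}.

Let $N,l$ be integers and $R\ge Nl$. Tile the enlarged region by a grid of rectangles $B$ with sides between $l$ and $2l$. Collect them into groups $P$ of $N\times N$ rectangles, in such a way that $\gamma$ runs along sides of groups, from one corner to another. Let $\bar h_B$ be the mean of $h$ over $B$ and the slab. Replace $Q$ by
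\[
\frac{g^2}4\int\sum_B\sum_{e\text{ inside }B}E_e^2+\min_\psi\Big(\sum_P\sum_{B\subset P}(\bar h_B-\psi_P)^2+5\,|\nabla\psi+s\gamma|^2\Big).
\]
Here $\psi_P$ is real and vanishes outside the region, and the last norm is taken on the coarse grid. Choose $\psi_P=\bar h_P$ and apply the Poincar\'e inequality, after subtracting the jump across $\gamma$. This bounds the minimum by $CN^2l^{-1}\int|\nabla h+s\gamma|^2$. So the new form is smaller than $Q$ if $l\ge CN^2\beta$.

\emph{Step 2: the planar model.} Write the minimum as a Gaussian integral, and integrate out the walks in each rectangle. The partition function of one slab becomes a multiple, independent of $s$, of
\[
\int e^{-5|\nabla\psi+s\gamma|^2}\prod_P\prod_{B\subset P}f_B(\psi_P)\,d\psi,\qquad
f_B(\psi)=\sum_{j\in\Z}\zeta_j\,e^{-\pi^2j^2}\cos(2\pi j\psi)>0 .
\]
Here $\zeta_j=\E\cos(2\pi j\bar h_B)$ for the walks in $B$, with one value pinned to $0$. By Lemma \ref{lem:ineq}(ii) and (iii), $0\le\zeta_j\le1$ and $\zeta_1\ge e^{-C\beta}$, uniformly in $l$. For $|t|\le\frac12$ we get
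\[
1-Ct^2\le f_B(t)/f_B(0)\le1-ce^{-C\beta}t^2 .
\]
So $\prod_{B\subset P}f_B$ concentrates at the integers as $N\to\infty$, uniformly in $l$.

Write $\psi_P=k_P+t_P$ with $k_P\in\Z$ and $|t_P|\le\frac12$. Let $s=0$ and condition on all other groups. The density of $t_P$ is then proportional to $\prod_{B\subset P}f_B$ times a periodized Gaussian, which varies by a bounded factor. We can thus fix $N$, and then $l$, so that the conditional expectation of $e^{40|t_P|}$ is at most $2$.

\emph{Step 3: Peierls estimate.} The integer flux $j=\nabla k+\gamma$ contains a self-avoiding path $\pi$ from one charge to the other, along which $j\ge1$. Subtracting the unit flux along $\pi$ gives a configuration for $s=0$, injectively for fixed $\pi$. On each edge of $\pi$,
\[
(j+\nabla t)^2-(j-1+\nabla t)^2\ge1-2|\nabla t| .
\]
At most $2|\pi|$ groups are adjacent to $\pi$, and $|\pi|\ge R':=R/(2Nl)$. For one slab, we conclude that
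\[
\frac{Z_1}{Z_0}\le\sum_\pi e^{-5|\pi|}\,\E\prod_{P\text{ adjacent to }\pi}e^{40|t_P|}\le\sum_{k\ge R'}(16e^{-5})^k\le e^{-R'}.
\]
There are $T/l$ slabs, so $V\ge R/(2Nl^2)$.
\end{proof}

\end{document}
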